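\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\db}{\,d\mathfrak{b}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}

\begin{document}

\title[Boltzmann equation with non-decaying data]{Global solutions of the Boltzmann equation with non-decaying data in pipes, layers and porous media and their large-time behavior}
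\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann equation with diffusely reflecting walls in unbounded pipes, layers and porous media, assuming no periodicity or other symmetry. We construct global solutions for data that do not decay at infinity and whose density varies slowly between two arbitrary positive bounds. In particular, the Maxwellian is stable under perturbations that are small in $L^\infty$ alone. For integrable perturbations we obtain the sharp heat equation rates, which answers a question of Chen, Duan and Zhang on the plane strip. The proof treats the local density as an unknown parameter in the collision kernel and establishes a large-scale De Giorgi--Nash estimate for the resulting linear equation.
\end{abstract}

\keywords{Boltzmann equation, diffuse reflection, unbounded domains, non-decaying data, large-scale regularity.}
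\maketitle

\section{Introduction}

\subsection{The Boltzmann equation}
Let $\Omega\subset\R^3$ be an unbounded connected open set with outward unit normal $n$. A hard sphere gas in $\Omega$, with walls at rest and at unit temperature, is described by
\begin{equation}\label{BE}
\begin{cases}
\partial_tF+\xi\cdot\nabla_xF=Q(F,F), & x\in\Omega,\ \xi\in\R^3,\\
F=\sqrt{2\pi}\,\sM(\xi)\int_{\xi_*\cdot n>0}F(t,x,\xi_*)\,\xi_*\cdot n\,d\xi_*, & x\in\partial\Omega,\ \xi\cdot n<0,\\
F(0,x,\xi)=F_0(x,\xi).
\end{cases}
\end{equation}
Here $\sM=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ and
\[
Q(F,G)=\frac12\int_{\R^3\times S^2}(F'G'_*+G'F'_*-FG_*-GF_*)\db,\qquad d\mathfrak b=|(\xi-\xi_*)\cdot\omega|\,d\xi_*d\omega .
\]
Stars and primes denote evaluation at $\xi_*$, at $\xi'=\xi-[(\xi-\xi_*)\cdot\omega]\omega$ and at $\xi_*'=\xi+\xi_*-\xi'$. The walls fix the velocity and the temperature of an equilibrium but not its density, so every $\rho\sM$ with constant $\rho>0$ is a steady state.

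Put $\chi_0=\sqrt\sM$, $F=\chi_0h$, $\sT=\partial_t+\xi\cdot\nabla_x$ and $\Gamma(g,u)=\chi_0^{-1}Q(\chi_0g,\chi_0u)$. Then \eqref{BE} becomes
\begin{equation}\label{NL}
\sT h=\Gamma(h,h),\qquad h(0)=h_0 .
\end{equation}
All kinetic equations below are supplemented with the diffuse reflection condition, which for an unknown $u$ reads
\begin{equation}\label{BC}
u=\sqrt{2\pi}\,\chi_0J\quad\text{for }x\in\partial\Omega,\ \xi\cdot n<0,\qquad J(t,x)=\int_{\xi\cdot n>0}u\chi_0\,\xi\cdot n\,d\xi .
\end{equation}

Let $\dist_\Omega$ be the geodesic distance in $\Omega$. We make three assumptions throughout.
\begin{itemize}
\item[(H1)] \emph{The walls are uniformly regular.} There is $r_0\in(0,\frac1{100})$ such that, in suitable orthonormal coordinates centered at any given point of $\partial\Omega$, the set $\Omega$ coincides in the ball $B(0,20r_0)$ with $\{x^3>\gamma(x^1,x^2)\}$. Here $\gamma\in C^2(\R^2)$, $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|\nabla\gamma|\le\frac1{10}$.
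\item[(H2)] \emph{A wall is never far away:} $\sup_{x\in\Omega}\dist(x,\partial\Omega)<\infty$.
\item[(H3)] \emph{At large scales $\Omega$ looks like $\R^d$,} $d\in\{1,2,3\}$. There are $C_0>0$ and $\Phi\in C^1(\overline\Omega;\R^d)$ such that
\[
|\nabla\Phi|\le1,\qquad \dist_\Omega(x,\tilde x)\le C_0\big(1+|\Phi(x)-\Phi(\tilde x)|\big),\qquad \sup_{y\in\R^d}\dist(y,\Phi(\Omega))<\tfrac12 .
\]
\end{itemize}
Condition (H3) says that $\Phi$ is a rough isometry in the sense of Kanai \cite{Kanai}. The number $\frac12$ is a normalization, obtained by multiplying $\Phi$ by a small constant.

Winding pipes of variable cross-section are examples with $d=1$, and layers between two uneven walls are examples with $d=2$. For $d=3$ one may take the complement of any uniformly separated, relatively dense family of equal balls. We also allow $\Omega=\Omega'\times(\R/\mathbb Z)$ with $\Omega'\subset\R^2$. Solutions that do not depend on the periodic variable then solve the plane problem in $\Omega'$.

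\subsection{Notations}
Fix $\beta>4$ and let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The inner product and the norm of $L^2_\xi$ are $(\cdot,\cdot)_\xi$ and $|\cdot|_2$. With the collision frequency $\nu(\xi)=\int\sM_*\db$, which is comparable to $\langle\xi\rangle$, we set
\[
|u|_\nu=|\nu^{1/2}u|_2,\qquad |u|_{\infty,\beta}=\esssup_\xi\,\langle\xi\rangle^\beta|u|,\qquad \rho[u]=(u,\chi_0)_\xi,\qquad u^\perp=u-\rho[u]\chi_0 .
\]
For functions of $(x,\xi)$ the basic norms are
\[
\|u\|=\esssup_{x\in\Omega}|u(x)|_{\infty,\beta},\qquad \|u\|_{L^p}=\Big(\int_\Omega|u(x)|_2^p\,dx\Big)^{1/p}.
\]
For $y\in\R^d$ and $R\ge1$ let $\Omega_R(y)=\{x\in\Omega:|\Phi(x)-y|<R\}$ and
\[
\|u\|_{R,y}^2=R^{-d}\int_\Omega e^{-|\Phi(x)-y|/R}\,|u(x)|_2^2\,dx .
\]
By (H1), a geodesic ball of radius $r\le r_0$ contains a Euclidean ball of radius $r/10$. Together with (H3) this shows that the volume of $\Omega_R(y)$ is comparable to $R^d$. Hence $\|\chi_0\|_{R,y}$ is comparable to $1$, and $\|u\|_{R,y}\le C\|u\|$.

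Fix $0\le\psi\in C_c^\infty(\R^d)$, supported in $\{|y|<2\}$ and positive on $\{|y|\le1\}$, with $\int\psi=1$. The \emph{local mean density} of $u$ is
\[
\bar u(t,y)=\frac1{m(y)}\int_\Omega\psi(y-\Phi(x))\,\rho[u](t,x)\,dx,\qquad m(y)=\int_\Omega\psi(y-\Phi(x))\,dx .
\]
The function $m$ lies between two positive constants.

A \emph{solution} of $\sT u=G$ on $[0,T]$ is a distributional solution with $\sup_t(\|u(t)\|+\|\nu^{-1}G(t)\|)<\infty$. Such a function is absolutely continuous along almost every characteristic. It has traces on the wall and at every time, which obey the same bound, and Green's formula holds for it and for the product of two such functions; see \cite{BP} and \cite[Chapter 9]{CIP}.

We write $A\lesssim B$ for $A\le CB$. Unless indicated otherwise, $C$ depends only on $\Omega$, $\Phi$, $\psi$, $\beta$ and the density bounds $\rho_\pm$ or $z_\pm$ introduced below.

\subsection{Review of previous works and main objectives}
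Global solutions near a Maxwellian were first constructed on the torus by Ukai \cite{Ukai}. The whole space has been treated by energy methods \cite{Guo04}, by the entropy inequality \cite{Guo10b} and by Green's functions \cite{LiuYu}, and exterior domains by Ukai and Asano \cite{UA}. In bounded domains with diffuse reflection, the $L^2$--$L^\infty$ method of Guo \cite{Guo10} gives exponential convergence; see also \cite{EGKM}.

Non-compact walls have been studied only recently. Chen, Duan and Zhang \cite{CDZ} obtained global solutions in the flat layer $\R^2\times(-1,1)$ for data whose horizontal Fourier transform is small in $L^1_k\cap L^p_k$, $p>2$, together with almost optimal decay rates. Chen, Duan and Liu \cite{CDL} analyzed the spectrum in the same layer and proved convergence to the two-dimensional heat equation. Chen, Chen and Duan \cite{CCD} treated the half-space. In all three works the decay comes from the Fourier transform along flat walls.

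In the strip $\R\times(-1,1)$ this decay is too slow to close the nonlinear estimates. Global existence there was proved in \cite{CDZ} under the assumption that the perturbation and its time derivative are initially small in $L^2\cap L^\infty$. The authors pose it as an open problem to show that the solution decays like a solution of the one-dimensional heat equation, and \cite{CCD} records the large-time behavior as still unknown.

These results also require the perturbation to be small in a norm that is integrated over the whole domain. This excludes a gas in an infinite pipe whose two ends are at different pressures, however small the difference. It also excludes a generic bounded perturbation of $\sM$. We therefore ask two questions.
\begin{itemize}
\item[(Q1)] Does \eqref{BE} have global solutions for bounded data with no decay or periodicity at infinity? In particular, is $\sM$ stable in $L^\infty$?
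\item[(Q2)] Do localized perturbations decay at the rate of the $d$-dimensional heat equation, in the strip and in domains where the Fourier transform is not available?
\end{itemize}
For a scalar diffusion equation, (Q1) would follow from the maximum principle. The Boltzmann equation has no such principle, and for the data in (Q1) the relative entropy is infinite.

Our starting point is an observation made by Jin, Shao and Wang \cite{JSW} for a different problem, the Boltzmann equation in $\R^3$ with a collision kernel that depends on a random parameter $z$. Changing $z$ does not change the collision invariants, so the $z$-derivative of the linearized operator is microscopic on both sides. Each microscopic projection next to the Green's operator gains a factor $(1+t)^{-1/2}$. They deduce that the $k$-th derivative of the solution in $z$ decays as fast as the solution itself, up to a factor $(\ln(1+t))^{k-1}$.

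Thus a change of the collision kernel has the same scaling as a change of the coefficient in a diffusion equation. Our objective is to use this fact when the parameter is the unknown density of the gas. We use the observation of \cite{JSW}, but none of its estimates.

\subsection{The main results}
The first theorem answers (Q1).

\begin{theorem}\label{T1}
Assume $(\mathrm{H1})$--$(\mathrm{H3})$ and let $0<\rho_-\le\rho_+<\infty$. There are constants $\alpha\in(0,1)$, $\delta_0>0$ and $C$ with the following property. For every $\delta\in(0,\delta_0]$ there is $\varepsilon>0$ such that, if $h_0\ge0$ and
\begin{equation}\label{data}
\rho_-\le\rho_0\le\rho_+,\qquad \|\nabla\rho_0\|_{L^\infty(\Omega)}+\|h_0-\rho_0\chi_0\|\le\varepsilon
\end{equation}
for some $\rho_0\in W^{1,\infty}(\Omega)$, then \eqref{NL} has a unique global solution satisfying
\begin{equation}\label{class}
\rho_--\delta\le\rho[h]\le\rho_++\delta,\qquad \|h^\perp(t)\|\le\delta\qquad\text{for all }t\ge0 .
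\end{equation}
This solution is nonnegative. For every constant $\mu$ it satisfies
\begin{align}
\|h(t)-\mu\chi_0\|&\le C\|h_0-\mu\chi_0\|,\label{stab}\\
\|h(t)-\bar h(t,\Phi(\cdot))\chi_0\|&\le C(1+t)^{-\alpha/2}\|h_0-\mu\chi_0\|,\label{loceq}
\end{align}
and, for $t/2\le t'\le t$ and $y,y'\in\R^d$,
\begin{equation}\label{holder}
|\bar h(t,y)-\bar h(t',y')|\le C\Big(\frac{1+|y-y'|+\sqrt{t-t'}}{\sqrt{1+t}}\Big)^\alpha\|h_0-\mu\chi_0\| .
\end{equation}
\end{theorem}

\begin{remark}
With $\rho_0\equiv\mu=1$, estimate \eqref{stab} is the Lyapunov stability of $\sM$ under perturbations that are only assumed to be small in $\|\cdot\|$. In general the ratio $\rho_+/\rho_-$ is arbitrary, so the solution need not be close to any global Maxwellian. For example, the theorem applies to a pipe whose ends are at any two pressures, provided that the initial transition between them is slow.
\end{remark}

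The second theorem answers (Q2). It requires no smallness of an integral norm.

\begin{theorem}\label{T2}
Let $h$ be the solution in Theorem \ref{T1}, let $\mu$ be a constant, and put $f=h-\mu\chi_0$ and $f_0=f(0)$.

$(\mathrm I)$ If $|f_0(x)|_2\to0$ as $|\Phi(x)|\to\infty$, then $\|f(t)\|\to0$ as $t\to\infty$.

$(\mathrm{II})$ If $1\le p<\infty$ and $N_p:=\|f_0\|+\|f_0\|_{L^p}<\infty$, then
\[
\|f(t)\|\le\frac{CN_p}{(1+t)^{\frac d{2p}}},\qquad\text{and, if }p\le2,\qquad \|f(t)\|_{L^2}\le\frac{CN_p}{(1+t)^{\frac d2(\frac1p-\frac12)}} .
\]

$(\mathrm{III})$ If $N_1<\infty$ and $\int_\Omega\rho[f_0]\,dx\ne0$, then there is $c>0$, depending on $f_0$, such that
\[
\|f(t)\|\ge c\,t^{-d/2},\qquad \|f(t)\|_{L^2}\ge c\,t^{-d/4}\qquad\text{for }t\ge1 .
\]
\end{theorem}

\begin{remark}
For $\Omega=\R\times(-1,1)\times(\R/\mathbb Z)$ we have $d=1$. Data independent of the last variable give solutions in the strip, by uniqueness. Integrable perturbations therefore decay like $t^{-1/4}$ in $L^2$ and like $t^{-1/2}$ in $L^\infty$, and both rates are sharp. This settles the problem posed in \cite{CDZ}.
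\end{remark}

The same estimates give a Liouville theorem. It excludes nontrivial steady or time-periodic flows near local equilibrium with density bounded above and below.

\begin{corollary}\label{C1}
A solution of $\sT h=\Gamma(h,h)$ on $(-\infty,0]$ with $\rho_-\le\rho[h]\le\rho_+$ and $\sup_t\|h^\perp(t)\|\le\delta_0$ is a constant multiple of $\chi_0$.
\end{corollary}

\begin{remark}
The proof uses compactness, so it gives no explicit value of $\varepsilon$. Uniqueness is proved in the class \eqref{class}. We do not identify an asymptotic profile, as \cite{CDL} does in the flat layer. Assumption $(\mathrm{H2})$ excludes the half-space and exterior domains, about which we make no claim.
\end{remark}

We describe the main steps. Let $\sL=2\Gamma(\chi_0,\cdot)$ be the linearized collision operator. Since $\Gamma(\chi_0,\chi_0)=0$, we have the exact identity
\begin{equation}\label{key}
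\Gamma(h,h)=z\sL h+\Gamma(h^\perp,h^\perp),\qquad z=\rho[h](t,x).
\end{equation}
So $h$ solves a linear equation $\sT u=\sA u$, where $\sA u=z\sL u+\Gamma(h^\perp,u^\perp)$ and the collision kernel carries the parameter $z$. Mass is the only quantity that both the collisions and the walls conserve. Hence $u\mapsto u^\perp$ takes the place of the microscopic projection, and $\sA$ is microscopic on both sides: $(\sA u,v)_\xi=(\sA u^\perp,v^\perp)_\xi$. As in \cite{JSW}, each side gains a factor $t^{-1/2}$. We prove this in averaged form in Lemma \ref{energy}, for every measurable $z$ between two positive constants.

Here $z$ is not close to a constant, so we cannot expand in it. Instead we rescale space by $R$ and time by $R^2$ and let $R\to\infty$. The two gains make the rescaled mass flux, density gradient and dissipation bounded. Comparing the limit of the kinetic energy inequality with the energy identity of the limit, we find that every limit solves a \emph{scalar} uniformly parabolic equation with measurable coefficients (Lemma \ref{limit}). That equation has a maximum principle and satisfies the De Giorgi--Nash estimate. We transfer both back to the kinetic equation at large scales, although its solutions may be discontinuous at small scales \cite{Kim}. The resulting bounds depend only on the range of $z$, and this closes the nonlinear problem.

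Several tools are borrowed. The transfer of regularity by compactness is the method of Avellaneda and Lin \cite{AL}. The identification of the limiting flux through the energy is in the spirit of Murat and Tartar \cite{MT}. For parabolic equations, the passage from H\"older estimates to kernel bounds is due to Auscher \cite{Aus}. Lemma \ref{Linf} is a version of the $L^2$--$L^\infty$ estimate of \cite{Guo10}. Lemma \ref{poincare} combines the macroscopic equations of \cite{Guo04} with space-time Poincar\'e inequalities and propagation along characteristics, for which see \cite{AAMN,DHHM}.

\subsection{Organization of the paper}
Section \ref{S2} collects facts on the collision operator, the transport equation and scalar parabolic equations. Section \ref{S3} treats the linear equation with a measurable collision parameter. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}.

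\section{Preliminaries}\label{S2}

\subsection{Collision operators and macro-micro projections}
Let $\sP_0$ be the orthogonal projection of $L^2_\xi$ onto $\ker\sL=\operatorname{span}\{\chi_0,\xi\chi_0,|\xi|^2\chi_0\}$, and let $\sP_1=\mathsf I-\sP_0$. The gain part of $\Gamma$ is
\[
\Gamma_+(g,u)=\frac12\int\chi_0(\xi_*)(g'u'_*+u'g'_*)\db .
\]
The operator $\sL=-\nu+\sK$ is symmetric and commutes with the reflection $\xi\mapsto-\xi$. We use the classical estimates \cite{Grad}, \cite[Chapter 7]{CIP}
\begin{gather}
|\sP_1u|_\nu^2\lesssim-(\sL u,u)_\xi,\qquad |\nu^{-1/2}\sL u|_2\lesssim|\sP_1u|_\nu,\label{gap}\\
|\sK u|_{\infty,\beta+1}+|\Gamma_+(\chi_0,u)|_{\infty,\beta}\lesssim|u|_{\infty,\beta},\qquad |\sK u|_{\infty,0}\lesssim|u|_2 .\label{K}
\end{gather}
Treating large and bounded $\xi$ separately, we deduce that for every $\sigma>0$
\begin{equation}\label{Kint}
|\sK u|_{\infty,\beta}\le\sigma|u|_{\infty,\beta}+C_\sigma|u|_2 .
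\end{equation}
Let $\Gamma^*(g,\cdot)$ denote the adjoint of $\Gamma(g,\cdot)$ in $L^2_\xi$.

\begin{lemma}\label{gamma}
We have $(\Gamma(g,u),\chi_0)_\xi=0$ and $|(\Gamma(g,u),v)_\xi|\lesssim|g|_\nu|u|_\nu|v|_\nu$. Moreover,
\[
|\nu^{-1}\Gamma_+(g,u)|_{\infty,\beta}+|\nu^{-1}\Gamma(g,u)|_{\infty,\beta}+|\nu^{-1}\Gamma^*(g,u)|_{\infty,\beta}\lesssim|g|_{\infty,\beta}|u|_{\infty,\beta}.
\]
\end{lemma}

\begin{proof}
The symmetries of the collision integral give
\[
\Gamma^*(g,v)=\frac12\int g_*\big(v'\chi_0(\xi'_*)+v'_*\chi_0(\xi')-v\chi_0(\xi_*)-v_*\chi_0(\xi)\big)\db ,
\]
which vanishes for $v=\chi_0$. Multiply by $u$, integrate in $\xi$, and apply the Cauchy--Schwarz inequality with respect to $d\mathfrak b\,d\xi$. The factor $ug_*$ has norm $\lesssim|u|_\nu|g|_\nu$, and each of the four terms in parentheses has norm $|v|_\nu$. This proves the trilinear bound.

Conservation of energy gives $\langle\xi\rangle\le\langle\xi'\rangle\langle\xi'_*\rangle$, and the bounds for $\Gamma_+$ and $\Gamma$ follow. It also shows that each of the four terms is $\lesssim\langle\xi\rangle^{-\beta}|v|_{\infty,\beta}$. Since $\beta>4$, we have $\int|g_*|\db\lesssim\nu|g|_{\infty,\beta}$, which gives the bound for $\Gamma^*$.
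\end{proof}

\subsection{The damped transport equation}
Fix $0<z_-\le z_+$ and put $\kappa=\frac14z_-\min\nu$.

\begin{lemma}\label{damped}
Let $\lambda(t,x,\xi)$ be measurable with $\frac12z_-\nu\le\lambda\le2z_+\nu$. The problem $\sT u+\lambda u=G_1+G_2$, $u(0)=u_0$, has a unique solution on $[0,T]$ whenever the right side below is finite, and
\[
\sup_{t\le T}\|u(t)\|\lesssim\|u_0\|+T\sup_{t\le T}\|G_1(t)\|+\sup_{t\le T}\|\nu^{-1}G_2(t)\| .
\]
If $u_0\ge0$ and $G_1+G_2\ge0$, then $u\ge0$.
\end{lemma}

\begin{proof}
Let $\tau=\tau(x,\xi)=\inf\{s>0:x-s\xi\notin\Omega\}$ and $\mathcal E(s)=\exp(-\int_0^s\lambda(t-s',x-s'\xi,\xi)ds')$. The problem is equivalent to
\begin{equation}\label{mild}
\begin{aligned}
u(t,x,\xi)={}&\mathbf 1_{t<\tau}\,\mathcal E(t)u_0(x-t\xi,\xi)+\mathbf 1_{\tau\le t}\,\mathcal E(\tau)\sqrt{2\pi}\,\chi_0(\xi)J(t-\tau,x-\tau\xi)\\
&+\int_0^{\min(t,\tau)}\mathcal E(s)(G_1+G_2)(t-s,x-s\xi,\xi)\,ds .
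\end{aligned}
\end{equation}
Inserting \eqref{mild} into the definition of $J$ gives $J=\mathcal RJ+J_0$. The positive operator $\mathcal R$ comes from the second term, and $J_0$ from the other two.

The measure $\sqrt{2\pi}\,\sM\,\xi\cdot n\,d\xi$ is a probability on $\{\xi\cdot n>0\}$. By (H1), $\tau(x,\xi)\ge r_0$ when $x\in\partial\Omega$ and $|\xi-n(x)|<\frac14$. Since $\lambda\ge2\kappa$, we obtain for $0\le\kappa'\le\kappa$
\begin{equation}\label{q}
\sup e^{\kappa't}|\mathcal RJ|\le q\sup e^{\kappa't}|J|,\qquad q:=\sup_{x\in\partial\Omega}\sqrt{2\pi}\int_{\xi\cdot n>0}e^{-\kappa\tau}\sM\,\xi\cdot n\,d\xi<1 .
\end{equation}
Thus $J=\sum_{k\ge0}\mathcal R^kJ_0$. All assertions now follow from \eqref{mild}, because $\mathcal E\le1$ and $\int\mathcal E(s)\nu\,ds\lesssim1$.
\end{proof}

\subsection{Two classical estimates}
The first is the inequality of Ne\v cas \cite{Necas,AG}. On a bounded connected Lipschitz domain, $\inf_{\mu\in\R}\|v-\mu\|_{H^{-k}}\le C\|\nabla v\|_{H^{-k-1}}$ for every integer $k\ge0$. Applying it with $k=2,1,0$ gives
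\begin{equation}\label{necas}
\inf_{\deg P\le2}\|v-P\|_{L^2}\le C\|\nabla^3v\|_{H^{-3}} ,
\end{equation}
where the infimum is over polynomials.

The second is the H\"older estimate of Nash and Moser \cite{Nash,Moser}. For the version with a time-independent weight, see \cite{PE,SC,Sturm}.

\begin{theorem}\label{nash}
Let $m_\infty(Y)$ and the symmetric matrix $A(s,Y)$ be measurable, with $\Lambda^{-1}\le m_\infty\le\Lambda$ and $\Lambda^{-1}I\le A\le\Lambda I$. There are $\alpha_0\in(0,1)$ and $C$, depending only on $d$ and $\Lambda$, such that every weak solution $\varrho\in L^\infty_sL^2_Y\cap L^2_sH^1_Y$ of
\begin{equation}\label{par}
m_\infty\partial_s\varrho=\nabla\cdot(A\nabla\varrho)
\end{equation}
in $(0,1)\times\{|Y|<2\}$ has a continuous representative on $[\frac12,1]\times\{|Y|\le1\}$, and on this set
\[
|\varrho(1,0)|\le C\|\varrho\|_{L^2},\qquad |\varrho(s,Y)-\varrho(1,0)|\le C(\sqrt{1-s}+|Y|)^{\alpha_0}\|\varrho\|_{L^2}.
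\]
\end{theorem}

\section{The linearized problem}\label{S3}

Let $\eta>0$. We call a measurable family of operators $\sA(t,x)=z(t,x)\sL+\sB(t,x)$ \emph{admissible} if $z_-\le z\le z_+$ and
\begin{equation}\label{adm}
|(\sB u,v)_\xi|\le\eta|u^\perp|_\nu|v^\perp|_\nu,\qquad |\nu^{-1}\sB u|_{\infty,\beta}+|\nu^{-1}\sB^*u|_{\infty,\beta}\le\eta|u|_{\infty,\beta}.
\end{equation}
No regularity in $(t,x)$ is assumed. We study
\begin{equation}\label{LP}
\sT u=\sA u,\qquad u(0)=u_0 .
\end{equation}
Since $\sA\chi_0=\sA^*\chi_0=0$, the function $u-\mu\chi_0$ is a solution whenever $u$ is, and mass is locally conserved. The number $\eta$ will be decreased finitely many times. The goal of this section is the following theorem.

\begin{theorem}\label{TL}
There are $\eta>0$, $\alpha\in(0,1)$ and $R_0\ge1$ such that, for every admissible $\sA$ on $[0,T]$ and every $u_0$ with $\|u_0\|<\infty$, problem \eqref{LP} has a unique solution. With $R(t)=\max(R_0,\sqrt t)$, it has the following properties for $t\le T$.

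$(\mathrm I)$ For all $y\in\R^d$ we have $\|u(t)\|_{R_0,y}\lesssim\|u_0\|_{R(t),y}$. Moreover,
\begin{equation}\label{sup}
\|u(t)\|\lesssim e^{-\kappa t}\|u_0\|+\sup_y\|u_0\|_{R(t),y}\lesssim\|u_0\| .
\end{equation}

$(\mathrm{II})$ We have
\[
\|u(t)-\bar u(t,\Phi(\cdot))\chi_0\|+\sup_y|\nabla\bar u(t,y)|\lesssim(1+t)^{-\alpha/2}\|u_0\|,
\]
and, for $t/2\le t'\le t$,
\[
|\bar u(t,y)-\bar u(t',y')|\lesssim\Big(\frac{1+|y-y'|+\sqrt{t-t'}}{\sqrt{1+t}}\Big)^\alpha\|u_0\| .
\]

$(\mathrm{III})$ For every $\sigma>0$ there is $T_\sigma$ such that, for $t\ge T_\sigma$,
\[
\inf\bar u(0,\cdot)-\sigma\|u_0\|\le\bar u(t,y)\le\sup\bar u(0,\cdot)+\sigma\|u_0\| .
\]
None of the constants depends on $\sA$, $u_0$ or $T$.
\end{theorem}

\subsection{The solution operator}
Write $\|u\|_{\rm loc}=\sup_y\|u\|_{L^2(\Omega_1(y)\times\R^3)}$.

\begin{lemma}\label{Linf}
If $\eta$ is small, the problem $\sT u=\sA u+g$, $u(0)=u_0$, has a unique solution on $[0,T]$, and
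\begin{gather}
\sup_{t\le T}\|u(t)\|\le C_T\Big(\|u_0\|+\sup_{t\le T}\|\nu^{-1}g(t)\|\Big),\label{finite}\\
\|u(t)\|\lesssim e^{-\kappa t}\|u_0\|+\sup_{s\le t}e^{-\kappa(t-s)}\big(\|u(s)\|_{\rm loc}+\|\nu^{-1}g(s)\|\big).\label{L2Linf}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma \ref{damped} with $\lambda=z\nu$, $G_1=z\sK u$ and $G_2=\sB u+g$. For small $\eta$ this defines a contraction on time intervals of a fixed short length. Existence, uniqueness and \eqref{finite} follow.

For \eqref{L2Linf}, take essential suprema over $0\le t\le T$ and over $x$ to define
\begin{gather*}
H=\sup e^{\kappa t}\|u(t)\|,\qquad H_2=\sup e^{\kappa t}|u(t,x)|_2,\qquad H_J=\sup e^{\kappa t}|J(t,x)|,\\
H_{\rm loc}=\sup e^{\kappa t}\|u(t)\|_{\rm loc},\qquad Z=\|u_0\|+\sup e^{\kappa t}\|\nu^{-1}(\sB u+g)(t)\| .
\end{gather*}
By \eqref{mild},
\begin{equation}\label{ptw}
e^{\kappa t}|u|\lesssim\langle\xi\rangle^{-\beta}(Z+H_J)+\mathcal I,\qquad
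\mathcal I=\int_0^{\min(t,\tau)}e^{-\kappa s}\,e^{\kappa(t-s)}|\sK u|(t-s,x-s\xi,\xi)\,ds .
\end{equation}
We claim that, for every $\sigma>0$ and both at interior points and on the wall,
\begin{equation}\label{I}
|\mathcal I(t,x,\cdot)|_2\le\sigma H+C_\sigma H_{\rm loc}.
\end{equation}
By \eqref{K}, the part of $\mathcal I$ where $s\notin[1/\Lambda,\Lambda]$ or $|\xi|>\Lambda$ has $L^2_\xi$ norm at most $\sigma H$ when $\Lambda$ is large. In the remaining part we use $|\sK u|\lesssim|u|_2$, Minkowski's inequality in $s$, and the change of variables $\xi\mapsto x-s\xi$. This map has Jacobian $s^3\ge\Lambda^{-3}$ and bounded multiplicity, and it takes values in $\Omega_{\Lambda^2+1}(\Phi(x))$. So the remaining part contributes at most $C_\Lambda H_{\rm loc}$, which proves \eqref{I}.

The equation $J=\mathcal RJ+J_0$, together with \eqref{q} and \eqref{I}, gives $(1-q)H_J\lesssim Z+\sigma H+C_\sigma H_{\rm loc}$. By \eqref{ptw}, the same bound holds for $H_2$. Next, \eqref{ptw} and \eqref{Kint} give
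\[
H\lesssim Z+H_J+\sigma'H+C_{\sigma'}H_2\qquad\text{for every }\sigma'>0 .
\]
Choosing first $\sigma'$ and then $\sigma$ small, we obtain $H\lesssim Z+H_{\rm loc}$. The term $\sB u$ contributes at most $\eta H$ to $Z$ and is absorbed. Since $T$ is arbitrary, \eqref{L2Linf} follows.
\end{proof}

\subsection{A local Poincar\'e inequality}
Collisions control only $\sP_1u$. The next lemma shows that a nearby wall supplies control of everything else except one constant.

\begin{lemma}\label{poincare}
There is $N\ge2$ with the following property. Let $I$ be a time interval of length $1$, let $y\in\R^d$, and let $u$ be a solution of some equation $\sT u=G$ on $I$ satisfying \eqref{BC}. Then
\[
\inf_{\mu\in\R}\int_I\int_{\Omega_2(y)}|u-\mu\chi_0|_\nu^2\,dxdt\lesssim X^2:=\int_I\int_{\Omega_N(y)}\big(|\sP_1u|_\nu^2+|\nu^{-1/2}\sT u|_2^2\big)\,dxdt .
\]
\end{lemma}

\begin{proof}
All sets used below lie within a bounded geodesic distance of $\Omega_2(y)$. They are therefore contained in $\Omega_N(y)$ for a fixed $N$. Write $r=r_0$, $I=(0,1)$, and $\|\cdot\|_U$ for the norm of $L^2(I\times U\times\R^3)$. Since $|v|_\nu\lesssim|v|_2+|\sP_1v|_\nu$, it suffices to estimate unweighted norms.

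Let $\mathcal N$ be the finite-dimensional space of functions $p=(a+b\cdot\xi+c|\xi|^2)\chi_0$ such that $\sT p=0$ and $a,b,c$ are polynomials in $(t,x)$ of degree at most two.

\emph{Step 1. If $B\subset\Omega$ is a ball of radius $r$ or $5r$, then $\|u-p\|_B\lesssim X$ for some $p\in\mathcal N$.}

Write $\sP_0u=(a+b\cdot\xi+c|\xi|^2)\chi_0$. The coefficients of $\sT\sP_0u$ with respect to the thirteen independent functions $\chi_0$, $\xi^i\chi_0$, $\xi^i\xi^j\chi_0$, $\xi^i|\xi|^2\chi_0$ are, up to constant factors, the components of
\[
\mathcal S(a,b,c)=\big(\partial_ta,\ \ \partial_tb_i+\partial_ia,\ \ \partial_ib_j+\partial_jb_i+2\delta_{ij}\partial_tc,\ \ \partial_ic\big).
\]
Testing $\sT\sP_0u=\sT u-\sT\sP_1u$ with the dual basis gives $\|\mathcal S(a,b,c)\|_{H^{-1}(I\times B)}\lesssim X$.

Every third derivative of $(a,b,c)$ in $(t,x)$ is a linear combination of second derivatives of $\mathcal S(a,b,c)$. Indeed, $\partial_t^2b_i=\partial_t(\partial_tb_i+\partial_ia)-\partial_i\partial_ta$ is a combination of first derivatives of $\mathcal S$. So is $\partial_j\partial_kb_i$, because it is a combination of spatial derivatives of the symmetric gradient of $b$, and $\partial_k\partial_tc=\partial_t(\partial_kc)$. This covers all third derivatives of $b$. For $a$ and $c$, only $\partial_i\partial_j\partial_ka$ and $\partial_t^3c$ remain. The second and third components of $\mathcal S$ reduce these to third derivatives of $b$.

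By \eqref{necas}, there is a vector $P$ of polynomials of degree at most two with $\|(a,b,c)-P\|_{L^2(I\times B)}\lesssim X$. Then $\|\mathcal SP\|_{H^{-1}}\lesssim X$. As $P$ ranges over a finite-dimensional space, it lies within $CX$ of the kernel of $\mathcal S$. This proves Step 1.

\emph{Step 2. In the coordinates of $(\mathrm{H1})$, let $V=\Omega\cap B(0,2r)$. Then $\|u-\mu\chi_0\|_V\lesssim X$ for some $\mu\in\R$.}

Let $B=B(10re_3,5r)\subset\Omega$, take $p$ from Step 1, and put $v=u-p$. Then $\sT v=\sT u$ and $\sP_1v=\sP_1u$. Let $W=B(20re_3,2r)$, regarded as a set of velocities. For $x\in\overline V$ and $\xi\in W$, the point $x+s\xi$ lies in $\Omega$ for $0<s\le\frac12$, and in $B$ for $\frac9{20}\le s\le\frac12$. For $t<\frac12$ we have
\begin{equation}\label{char}
v(t,x,\xi)=v(t+s,x+s\xi,\xi)-\int_0^s\sT u(t+s',x+s'\xi,\xi)\,ds' .
\end{equation}
Taking $s=\frac12$ shows that the norm of $v$ in $L^2((0,\frac12)\times V\times W)$ is $\lesssim X$. For $t>\frac12$ we use velocities in $-W$ and integrate backward in time. On $\ker\sL$, the norms of $L^2(W)$ and $L^2(-W)$ are equivalent to $|\cdot|_2$. Hence $\|v\|_V\lesssim X$.

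Now use \eqref{char} for $x$ in the piece of wall $\Sigma=\{(x',\gamma(x')):|x'|<r\}$, and average over $s\in[\frac9{20},\frac12]$. For fixed $\xi\in W$, the map $(x',s)\mapsto(x',\gamma(x'))+s\xi$ is injective with Jacobian comparable to $r$. So the norm of $v$ in $L^2((0,\frac12)\times\Sigma\times W)$ is $\lesssim X$. On this set $\xi\cdot n<0$, and $u=\sqrt{2\pi}J\chi_0$ by \eqref{BC}. Since $1,\xi,|\xi|^2$ are independent on $W$, the coefficients $b,c$ of $p$ satisfy
\[
\|(b,c)\|_{L^2((0,1/2)\times\Sigma)}\lesssim X .
\]

It remains to show that the left side controls the distance from $p$ to $\R\chi_0$, uniformly in $\gamma$. By the Arzel\`a--Ascoli theorem and the finite dimension of $\mathcal N$, it suffices to show that $p\in\R\chi_0$ if $b$ and $c$ vanish on $(0,\frac12)\times\Sigma$ for some Lipschitz graph $\Sigma$. In that case $\nabla c=0$ gives $c=0$. Then $b(t,\cdot)$ is an infinitesimal rigid motion that vanishes at three non-collinear points, so $b=0$. Finally $\partial_ta=0$ and $\nabla a=0$. This proves Step 2.

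\emph{Step 3. Propagation away from the wall.}

Let $U_x$ be the geodesic ball of radius $r$ about $x$. By Steps 1 and 2, for each $x$ there is $p_x\in\mathcal N$ with $\|u-p_x\|_{U_x}\lesssim X$. If $\dist(x,\partial\Omega)<r$, we can take $p_x\in\R\chi_0$.

Suppose that $\|u-\mu\chi_0\|_{U_x}\lesssim X$ and $\dist_\Omega(x,\tilde x)\le r/2$. The set $U_x\cap U_{\tilde x}$ contains a Euclidean ball of radius $r/20$, on which $p_{\tilde x}-\mu\chi_0$ has norm $\lesssim X$. Equivalence of norms on $\mathcal N$ then gives $\|u-\mu\chi_0\|_{U_{\tilde x}}\lesssim X$.

By (H2) and (H3), all points of $\Omega_2(y)$ can be reached in a bounded number of such steps from one point near the wall. Since $\Omega_2(y)$ is covered by a bounded number of sets $U_x$, the lemma follows.
\end{proof}

\subsection{Balance laws and the gain of decay}
Let $u$ solve \eqref{LP}. Writing $\psi$ for $\psi(y-\Phi(x))$, define the following functions of $(t,y)$:
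\begin{gather*}
\cJ=\int_\Omega\psi\,\nabla\Phi\,(\xi\chi_0,u)_\xi\,dx,\qquad \cW=\frac12\int_\Omega\psi\,|u|_2^2\,dx,\qquad \cH=\frac12\int_\Omega\psi\,\nabla\Phi\,(\xi u,u)_\xi\,dx,\\
\cD=-\int_\Omega\psi\,(\sA u,u)_\xi\,dx,\qquad \cV=\int_{\Omega_2(y)}|u(t,x)-\bar u(t,y)\chi_0|_\nu^2\,dx .
\end{gather*}
On the wall, \eqref{BC} gives $\int u\chi_0\,\xi\cdot n\,d\xi=0$. With the Cauchy--Schwarz inequality it also gives $\int u^2\,\xi\cdot n\,d\xi\ge0$. Green's formula therefore yields, in the sense of distributions,
\begin{equation}\label{laws}
m\,\partial_t\bar u+\nabla_y\cdot\cJ=0,\qquad \partial_t\cW+\nabla_y\cdot\cH+\cD\le0 .
\end{equation}
We have $(\xi\chi_0,\chi_0)_\xi=0$ and, for every constant $\mu$,
\[
\nabla\bar u=\frac1m\int_\Omega(\nabla\psi)\,(\rho[u]-\mu)\,dx-\frac{\nabla m}{m}(\bar u-\mu).
\]
Consequently
\begin{equation}\label{grad}
|\bar u-\mu|+|\nabla\bar u|+|\cJ|+|\partial_t\bar u|\lesssim\|u(t)-\mu\chi_0\|_{L^2(\Omega_2(y)\times\R^3)} .
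\end{equation}
Now write $u=\bar u(t,y)\chi_0+(u-\bar u(t,y)\chi_0)$ in the definitions above, and use $|\xi|\lesssim\nu$ and $\sA\chi_0=\sA^*\chi_0=0$. This gives
\begin{equation}\label{struct}
|\nabla\bar u|^2+|\cJ|^2+|\cD|\lesssim\cV,\qquad 0\le\cW-\tfrac12m\bar u^2\lesssim\cV,\qquad |\cH-\bar u\cJ|\lesssim\cV .
\end{equation}

Call a positive integrable weight $w(t,y)$ \emph{slow} if $w(t,y)\le2w(t',y')$ whenever $|t-t'|\le1$ and $|y-y'|\le N+2$.

\begin{lemma}\label{coercive}
If $\eta$ is small, then for every time interval $I$ of length at least $1$ and every slow weight on $I\times\R^d$,
\[
\int_I\int_{\R^d}w\,\cV\,dydt\lesssim\int_I\int_{\R^d}w\,\cD\,dydt .
\]
\end{lemma}

\begin{proof}
Put $\cD_1=\int_\Omega\psi|\sP_1u|_\nu^2dx$. By \eqref{gap} and \eqref{adm},
\[
|\nu^{-1/2}\sT u|_2\lesssim|\sP_1u|_\nu+\eta|u^\perp|_\nu,\qquad \int_\Omega\psi|u^\perp|_\nu^2\,dx\lesssim\cV,\qquad \cD_1\le C\cD+C\eta\cV .
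\]
By \eqref{grad}, $\cV\lesssim\int_{\Omega_2(y)}|u-\mu\chi_0|^2_\nu dx$ for every $\mu$. Since $\int\psi=1$, Lemma \ref{poincare} gives, on each interval $I'\subset I$ of length $1$,
\[
\int_{I'}\cV(t,y)\,dt\lesssim\int_{I'}\int_{|y'-y|\le N+2}(\cD_1+\eta^2\cV)(t,y')\,dy'dt .
\]
Cover $I$ by such intervals with overlap at most two, and integrate against the slow weight. We obtain $\iint w\cV\le C\iint w\cD+C\eta\iint w\cV$, and the last term is absorbed.
\end{proof}

The second estimate in the next lemma is the gain of a half power of time. On the time scale $R^2$, the quantities $u^\perp$, $\cJ$ and $\nabla\bar u$ are smaller than $u$ by a factor $R^{-1}$.

\begin{lemma}\label{energy}
If $\eta$ is small, there is $R_0\ge1$ such that, for $R\ge R_0$, $y_0\in\R^d$ and $0\le t_2-t_1\le R^2$,
\begin{equation}\label{en1}
\|u(t_2)\|_{R,y_0}\lesssim\|u(t_1)\|_{R,y_0}.
\end{equation}
If in addition $t_2-t_1\ge1$, then
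\begin{equation}\label{en2}
R^{-d}\int_{t_1}^{t_2}\int_{\R^d}e^{-|y-y_0|/R}\,\cV\,dydt\lesssim\|u(t_1)\|^2_{R,y_0}.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=R^{-d}e^{-|y-y_0|/R}$, which is slow for $R\ge2(N+2)$. The quantity $e_R(t)=\int w\cW\,dy$ is comparable to $\|u(t)\|_{R,y_0}^2$. By \eqref{laws},
\begin{equation}\label{enb}
e_R(t_2)+\int_{t_1}^{t_2}\int w\cD\le e_R(t_1)+\frac1R\int_{t_1}^{t_2}\int w|\cH| .
\end{equation}
For small $\eta$ we have $\cD\ge C^{-1}\int\psi|u|_\nu^2dx-C\cW$, while $|\cH|\lesssim\int\psi|u|_\nu^2dx$. So for large $R$, Gronwall's inequality gives $e_R(t_2)\lesssim e_R(t_1)$ when $t_2-t_1\le1$.

If $t_2-t_1\ge1$, we use Lemma \ref{coercive} and the bound $|\cH|\lesssim(\cW\cV)^{1/2}+\cV$, which follows from \eqref{struct}. For large $R$, Young's inequality turns \eqref{enb} into
\[
e_R(t_2)+\frac1C\int_{t_1}^{t_2}\int w\cV\le e_R(t_1)+\frac C{R^2}\int_{t_1}^{t_2}e_R(t)\,dt .
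\]
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Large-scale limits}
Consider admissible operators $\sA_k$, radii $R_k\to\infty$, points $y_k\in\R^d$, and solutions $u_k$ of $\sT u_k=\sA_ku_k$ on $[0,R_k^2]$ with
\begin{equation}\label{norm}
\|u_k(0)\|_{R_k,y_k}\le1 .
\end{equation}
For $(s,Y)\in[0,1]\times\R^d$, evaluate the quantities associated with $u_k$ at $(t,y)=(R_k^2s,\,y_k+R_kY)$ and set
\[
\varrho_k=\bar u_k,\qquad m_k=m,\qquad j_k=R_k\cJ,\qquad \cV_k=R_k^2\cV,\qquad \cD_k=R_k^2\cD .
\]
Lemma \ref{energy} and \eqref{struct} give
\begin{equation}\label{bounds}
\sup_s\int e^{-|Y|}\varrho_k^2\,dY+\iint e^{-|Y|}\cV_k\,dYds\lesssim1,\qquad |\nabla\varrho_k|^2+|j_k|^2+|\cD_k|\lesssim\cV_k .
\end{equation}

\begin{lemma}\label{limit}
Along a subsequence, $m_k\to m_\infty$ weakly-$*$ in $L^\infty$ and $\varrho_k\to\varrho$ strongly in $L^2((0,1)\times\{|Y|<\ell\})$ for every $\ell$. The limit $\varrho$ is a weak solution of \eqref{par} in $(0,1)\times\R^d$, for a symmetric measurable $A$ and with $\Lambda\lesssim1$. If $\varrho_k(0,\cdot)\le\mu_k$ for constants $\mu_k\to\mu$, then $\varrho\le\mu$.
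\end{lemma}

\begin{proof}
By \eqref{laws}, $m_k\partial_s\varrho_k+\nabla\cdot j_k=0$. Let $\zeta\in C_c^\infty(\R^d)$ and $\delta_\tau\varrho_k(s)=\varrho_k(s+\tau)-\varrho_k(s)$. By \eqref{bounds},
\[
\int_0^{1-\tau}\!\!\int m_k\zeta^2|\delta_\tau\varrho_k|^2\,dYds=\int_0^{1-\tau}\!\!\int_s^{s+\tau}\!\!\int j_k(s')\cdot\nabla\big(\zeta^2\delta_\tau\varrho_k(s)\big)\,dYds'ds\le C_\zeta\tau .
\]
Since $m_k\gtrsim1$, this bound, \eqref{bounds} and the Riesz--Kolmogorov theorem give the strong convergence. We may also assume that $m_k\to m_\infty$ weakly-$*$, and that $\nabla\varrho_k\to\nabla\varrho$ and $j_k\to j$ weakly in $L^2$ on bounded sets. Then
\begin{equation}\label{cont}
m_\infty\partial_s\varrho+\nabla\cdot j=0 .
\end{equation}

Let $0\le\zeta\in C_c^\infty((0,1)\times\R^d)$ and $\sigma>0$. For large $k$, the weight $\zeta+\sigma e^{-|Y|}$ is slow in the original variables. Lemma \ref{coercive} and \eqref{bounds} give, with a constant $c_0\gtrsim1$,
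\[
c_0\iint\zeta\,(|\nabla\varrho_k|^2+|j_k|^2)\le\iint\zeta\,\cD_k+C\sigma .
\]
By \eqref{laws}, \eqref{struct} and \eqref{bounds},
\[
\iint\zeta\,\cD_k\le\iint\Big(\frac12m_k\varrho_k^2\,\partial_s\zeta+\varrho_kj_k\cdot\nabla\zeta\Big)+\frac{C_\zeta}{R_k}.
\]
We can pass to the limit on the right because $\varrho_k$ converges strongly. Letting $k\to\infty$, using weak lower semicontinuity, and then letting $\sigma\to0$, we obtain
\begin{equation}\label{ineq}
c_0\iint\zeta\,(|\nabla\varrho|^2+|j|^2)\le\iint\Big(\frac12m_\infty\varrho^2\,\partial_s\zeta+\varrho\,j\cdot\nabla\zeta\Big).
\end{equation}

On the other hand, $\nabla\varrho$ and $j$ are locally square integrable and $m_\infty$ does not depend on $s$. So we may test \eqref{cont} with $\zeta\varrho$, after mollifying in $s$. This shows that the right side of \eqref{ineq} equals $-\iint\zeta\,j\cdot\nabla\varrho$. Since $\zeta$ is arbitrary,
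\begin{equation}\label{ell}
-j\cdot\nabla\varrho\ge c_0\,(|\nabla\varrho|^2+|j|^2)\qquad\text{almost everywhere}.
\end{equation}

Where $\nabla\varrho=0$ we have $j=0$, and we put $A=I$. Elsewhere let $\mathbf e=\nabla\varrho/|\nabla\varrho|$ and $\mathbf p=-j/|\nabla\varrho|$. By \eqref{ell}, $\mathbf p\cdot\mathbf e\ge c_0$ and $|\mathbf p|\le1/c_0$. The matrix
\[
A=\frac{\mathbf p\otimes\mathbf p}{\mathbf p\cdot\mathbf e}+I-\mathbf e\otimes\mathbf e
\]
is symmetric and positive definite, with bounds depending only on $c_0$, and $j=-A\nabla\varrho$. Thus \eqref{cont} is \eqref{par}.

The bounds \eqref{bounds} hold up to $s=0$. Hence $\varrho\in C([0,1];L^2_{\rm loc})$, and $m_\infty\varrho(0)$ is the weak limit of $m_k\varrho_k(0)$. If $\varrho_k(0)\le\mu_k\to\mu$, it follows that $\varrho(0)\le\mu$. Testing \eqref{par} with $e^{-|Y|}(\varrho-\mu)_+$, which \eqref{bounds} allows, gives
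\[
\frac d{ds}\int m_\infty e^{-|Y|}(\varrho-\mu)_+^2\,dY\lesssim\int m_\infty e^{-|Y|}(\varrho-\mu)_+^2\,dY .
\]
Therefore $\varrho\le\mu$.
\end{proof}

\subsection{Decay of the oscillation}
Let $\alpha_0$ be the exponent of Theorem \ref{nash} for the constant $\Lambda$ of Lemma \ref{limit}, and put $\alpha=\alpha_0/2$.

\begin{lemma}\label{osc}
Let $u$ solve \eqref{LP} on $[0,t_0]$, where $R=\sqrt{t_0}\ge R_0$, and let $y_0\in\R^d$. There is a number $\mu_*=\mu_*(t_0,y_0)$ such that $|\mu_*|\lesssim\|u_0\|_{R,y_0}$ and
\begin{equation}\label{oscest}
\|u(t)-\mu_*\chi_0\|_{r,y_0}\lesssim\Big(\frac rR\Big)^\alpha\|u_0\|_{R,y_0}\qquad\text{for }R_0\le r\le R,\quad t_0-r^2\le t\le t_0 .
\end{equation}
\end{lemma}

\begin{proof}
For $R_0\le r\le R$ define
\[
E(r)=\min_{\mu\in\R}\|u(t_0-r^2)-\mu\chi_0\|_{r,y_0},
\]
and let $\mu_r$ be the minimizer. For $r'\le r$ we have $\|\cdot\|_{r',y_0}\le(r/r')^{d/2}\|\cdot\|_{r,y_0}$. Applying \eqref{en1} to $u-\mu_r\chi_0$ therefore gives
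\begin{equation}\label{crude}
E(r')+|\mu_{r'}-\mu_r|\lesssim(r/r')^{d/2}E(r),\qquad R_0\le r'\le r\le R .
\end{equation}

We claim that there are $\theta\in(0,\frac12)$ and $R_1\ge R_0/\theta$, independent of $\sA$, $u$, $t_0$ and $y_0$, such that
\begin{equation}\label{step}
E(\theta r)\le\theta^\alpha E(r)\qquad\text{for }R_1\le r\le R .
\end{equation}
Fix $\theta$, to be chosen below, and suppose that no such $R_1$ exists. By \eqref{crude}, $E(r)\neq0$ whenever \eqref{step} fails. After shifting time, subtracting $\mu_r\chi_0$ and normalizing, we obtain solutions $u_k$ on $[0,R_k^2]$ that satisfy \eqref{norm}, with $R_k\to\infty$ and $E_k(\theta R_k)>\theta^\alpha$.

Let $\varrho$ be given by Lemma \ref{limit} and put $\mu=\varrho(1,0)$. By Theorem \ref{nash} and \eqref{bounds}, we have $|\mu|\lesssim1$ and
\[
|\varrho(s,Y)-\mu|\lesssim(\theta+|Y|)^{\alpha_0}\qquad\text{for }1-2\theta^2\le s\le1,\quad|Y|\le1 .
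\]
By \eqref{en1} at scale $\theta R_k$, we have $E_k(\theta R_k)\lesssim\|u_k(R_k^2s)-\mu\chi_0\|_{\theta R_k,y_k}$ for every $s\in[1-2\theta^2,1-\theta^2]$. Averaging over these $s$ and using \eqref{struct} for $u_k-\mu\chi_0$, we obtain
\[
E_k(\theta R_k)^2\lesssim\theta^{-d-2}\int_{1-2\theta^2}^{1-\theta^2}\int e^{-|Y|/\theta}\big(|\varrho_k-\mu|^2+R_k^{-2}\cV_k\big)\,dYds .
\]
The term with $\cV_k$ tends to zero by \eqref{bounds}. On $\{|Y|\le1\}$ we use the strong convergence of $\varrho_k$. On $\{|Y|>1\}$ we use $e^{-|Y|/\theta}\le e^{1-1/\theta}e^{-|Y|}$ and \eqref{bounds}. Hence
\[
\theta^{\alpha_0}\le\limsup_{k\to\infty}E_k(\theta R_k)^2\le C\big(\theta^{2\alpha_0}+\theta^{-d}e^{-1/\theta}\big),
\]
where $C$ depends neither on $\theta$ nor on the sequence. This is false for small $\theta$, and \eqref{step} is proved.

Iterating \eqref{step}, and using \eqref{crude} for the remaining bounded ratio of scales, we find $E(r)\lesssim(r/R)^\alpha E(R)$ for $R_0\le r\le R$. Put $\mu_*=\mu_{R_0}$. Summing \eqref{crude} over the dyadic scales between $R_0$ and $r$ gives $|\mu_r-\mu_*|\lesssim(r/R)^\alpha E(R)$. Finally, $E(R)+|\mu_R|\lesssim\|u_0\|_{R,y_0}$. This proves the bound for $\mu_*$, and \eqref{oscest} follows from \eqref{en1} applied to $u-\mu_r\chi_0$.
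\end{proof}

\subsection{The proof of Theorem \ref{TL}}
Existence and uniqueness are contained in Lemma \ref{Linf}. For $t\le R_0^2$ put $\mu_*(t,y)=0$. Lemma \ref{osc} with $r=R_0$, or \eqref{en1} when $t\le R_0^2$, gives for all $(t,y)$
\begin{equation}\label{unit}
|\mu_*(t,y)|\lesssim\|u_0\|_{R(t),y},\qquad \|u(t)-\mu_*(t,y)\chi_0\|_{R_0,y}\lesssim R(t)^{-\alpha}\|u_0\|_{R(t),y}.
\end{equation}

\emph{Proof of $(\mathrm I)$.} The first estimate follows from \eqref{unit}. For $s\le t$ it implies
\[
\|u(s)\|_{\rm loc}\lesssim\Big(\frac{R(t)}{R(s)}\Big)^{d/2}\sup_y\|u_0\|_{R(t),y}\lesssim(1+t-s)^{d/4}\sup_y\|u_0\|_{R(t),y}.
\]
Inserting this into \eqref{L2Linf} proves \eqref{sup}.

\emph{Proof of $(\mathrm{II})$.} Let $v=u-\bar u(t,\Phi(x))\chi_0$. By \eqref{grad} and \eqref{unit},
\begin{equation}\label{vloc}
\sup_y\big(|\bar u-\mu_*|+|\nabla\bar u|+|\partial_t\bar u|\big)(t,y)+\|v(t)\|_{\rm loc}\lesssim(1+t)^{-\alpha/2}\|u_0\| .
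\end{equation}
The function $v$ satisfies \eqref{BC} and
\[
\sT v=\sA v-\big(\partial_t\bar u+(\nabla\Phi\,\xi)\cdot\nabla\bar u\big)\chi_0 .
\]
So \eqref{L2Linf} and \eqref{vloc} give $\|v(t)\|\lesssim(1+t)^{-\alpha/2}\|u_0\|$.

For the H\"older estimate let $r=R_0+|y-y'|+\sqrt{t-t'}$. If $r>\sqrt{t/2}$, the estimate follows from \eqref{sup}. Otherwise apply \eqref{oscest} at time $t'$, once with center $(t,y)$ and once with center $(t',y')$. The norms $\|\cdot\|_{r,y}$ and $\|\cdot\|_{r,y'}$ are comparable, so
\[
|\mu_*(t,y)-\mu_*(t',y')|\lesssim(r/\sqrt t)^\alpha\|u_0\| .
\]
By \eqref{vloc}, we may replace $\mu_*$ by $\bar u$.

\emph{Proof of $(\mathrm{III})$.} It suffices to prove the upper bound. If it fails for some $\sigma>0$, there are admissible operators, solutions $u_k$, times $t_k\to\infty$ and points $y_k$ such that
\[
\|u_k(0)\|=c_1,\qquad \bar u_k(t_k,y_k)>\mu_k+\sigma c_1,\qquad \mu_k:=\sup\bar u_k(0,\cdot).
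\]
Here the constant $c_1>0$ is chosen so that \eqref{norm} holds with $R_k=\sqrt{t_k}$. The numbers $\mu_k$ are bounded, and we may assume $\mu_k\to\mu$. Lemma \ref{limit} gives $\varrho_k\to\varrho\le\mu$. By the H\"older estimate in (II), however, $\varrho_k\ge\mu_k+\sigma c_1/2$ on a fixed neighborhood of $(1,0)$ in $[0,1]\times\R^d$ for all large $k$. This is a contradiction. \qed

\section{The nonlinear problem}\label{S4}

Set $z_-=\rho_-/2$ and $z_+=2\rho_+$, and take $\eta$ and $\alpha$ from Theorem \ref{TL}.

\subsection{Local solutions, uniqueness and positivity}
Call a solution $h$ of \eqref{NL} on $[0,T]$ \emph{controlled} if
\[
z_-\le\rho[h]\le z_+,\qquad \sup_{t\le T}\|h^\perp(t)\|\le\eta_1 .
\]
The constant $\eta_1$ is fixed in the next lemma.

\begin{lemma}\label{controlled}
If $\eta_1>0$ is small, the following statements hold.

$(\mathrm I)$ If $h$ is controlled, the operator $\sA u=\rho[h]\sL u+\Gamma(h^\perp,u^\perp)$ is admissible, and $u=h-\mu\chi_0$ solves $\sT u=\sA u$ for every constant $\mu$.

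$(\mathrm{II})$ Two controlled solutions with the same initial datum coincide.

$(\mathrm{III})$ A controlled solution with $h_0\ge0$ is nonnegative.
\end{lemma}

\begin{proof}
(I) Let $\sB u=\Gamma(h^\perp,u^\perp)$. Then $(\sB u,v)_\xi=(\Gamma(h^\perp,u^\perp),v^\perp)_\xi$ and $\sB^*v=(\Gamma^*(h^\perp,v))^\perp$. So Lemma \ref{gamma} gives \eqref{adm} with $C\eta_1$ in place of $\eta$. The equation is \eqref{key}.

(II) The difference $v=h_1-h_2$ satisfies
\[
\sT v=\Gamma(h_1+h_2,v)=z\sL v+\Gamma(h_1^\perp+h_2^\perp,v),\qquad z=\tfrac12\rho[h_1+h_2].
\]
Lemma \ref{damped} gives $\sup_{t\le T}\|v\|\le C(T+\eta_1)\sup_{t\le T}\|v\|$. So $v=0$ on a time interval of fixed length, and we iterate.

(III) We have $\sT h+\lambda h=\Gamma_+(h,h)$ with $\lambda=\int\chi_0(\xi_*)h_*\db$. Since $|\lambda-\rho[h]\nu|\lesssim\eta_1\nu$, Lemma \ref{damped} applies. With $h_-=\max(-h,0)$,
\[
\Gamma_+(h,h)\ge-2\Gamma_+(|h|,h_-)\ge-G_1-G_2,\qquad G_1=2z_+\Gamma_+(\chi_0,h_-),\quad G_2=2\Gamma_+(|h^\perp|,h_-).
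\]
Let $v$ solve $\sT v+\lambda v=G_1+G_2$ with $v(0)=0$. Then $v\ge0$ and $h+v\ge0$, so $h_-\le v$. By \eqref{K} and Lemmas \ref{gamma} and \ref{damped},
\[
\sup_{t\le T}\|h_-\|\le C(T+\eta_1)\sup_{t\le T}\|h_-\| .
\]
We conclude as in (II).
\end{proof}

For $\vartheta>0$, say that a function $g(x,\xi)$ is \emph{$\vartheta$-prepared} if there is $\tilde\rho\in W^{1,\infty}(\Omega)$ with
\[
\rho_--\vartheta\le\tilde\rho\le\rho_++\vartheta,\qquad \|\nabla\tilde\rho\|_{L^\infty}\le\vartheta,\qquad \|g-\tilde\rho\chi_0\|\le\vartheta .
\]
Such a function satisfies $\rho_--C\vartheta\le\rho[g]\le\rho_++C\vartheta$ and $\|g^\perp\|\le C\vartheta$.

\begin{lemma}\label{local}
For every $T>0$ there are $\vartheta(T)>0$ and $C(T)\ge1$ with the following property. If $h_0$ is $\vartheta$-prepared and $\vartheta\le\vartheta(T)$, then \eqref{NL} has a solution on $[0,T]$ that is $C(T)\vartheta$-prepared at every time.
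\end{lemma}

\begin{proof}
Take $\vartheta(T)\le\rho_-/2$, so that $z_-\le\tilde\rho\le z_+$. The function $v=h-\tilde\rho\chi_0$ must satisfy \eqref{BC} and
\[
\sT v=\tilde\rho\,\sL v+\Gamma(v,v)-(\xi\cdot\nabla\tilde\rho)\chi_0,\qquad \|v(0)\|\le\vartheta .
\]
Apply \eqref{finite} with $\sA=\tilde\rho\,\sL$, and use Lemma \ref{gamma}. For small $\vartheta$, the corresponding iteration is a contraction on the ball $\sup_{t\le T}\|v(t)\|\le C(T)\vartheta$.
\end{proof}

\subsection{The proof of the main theorem}
Let $\delta_0=\min(\eta_1,\rho_-/2)$, so that a solution satisfying \eqref{class} with $\delta\le\delta_0$ is controlled. Given $\delta$, fix $\vartheta\le\vartheta(1)$ so small that every $C(1)\vartheta$-prepared function satisfies the bounds in \eqref{class}.

Suppose that $h$ is a controlled solution on $[0,T]$ whose datum satisfies \eqref{data} with $\varepsilon\le1$. Then $\|h_0\|\lesssim1$ and $\rho_--C\varepsilon\le\bar h(0,\cdot)\le\rho_++C\varepsilon$. We require $C\varepsilon\le\vartheta/2$. By Lemma \ref{controlled}(I), Theorem \ref{TL} applies to $u=h$. Its parts (II) and (III) provide a time $T_*$, independent of $\varepsilon$, $h$ and $T$, such that
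\begin{equation}\label{prep}
h(t)\text{ is $\vartheta$-prepared for }T_*\le t\le T,\quad\text{with }\tilde\rho(x)=\bar h(t,\Phi(x)).
\end{equation}

Now require also that $\varepsilon\le\vartheta(T_*)$ and $C(T_*)\varepsilon\le\vartheta$. By Lemma \ref{local}, there is a solution on $[0,T_*]$ that satisfies \eqref{class}.

Suppose that a solution satisfying \eqref{class} has been constructed on $[0,T]$ for some $T\ge T_*$. It is controlled, so $h(T)$ is $\vartheta$-prepared by \eqref{prep}. Lemma \ref{local} extends the solution to $[0,T+1]$, and the extension is $C(1)\vartheta$-prepared on $[T,T+1]$. So it still satisfies \eqref{class}. By induction the solution is global.

Uniqueness and nonnegativity follow from Lemma \ref{controlled}. Estimates \eqref{stab}--\eqref{holder} are parts (I) and (II) of Theorem \ref{TL} for $u=h-\mu\chi_0$. This proves Theorem \ref{T1}. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
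The solution is controlled on every interval $[-T,0]$, and $\|h(-T)\|\lesssim1$. Apply Theorem \ref{TL}(II) with initial time $-T$ and let $T\to\infty$. The first estimate gives $h=\bar h(t,\Phi(x))\chi_0$, and the second shows that $\bar h$ is constant.
\end{proof}

\section{Optimal decay rates}\label{S5}

By Lemma \ref{controlled}(I), the function $f=h-\mu\chi_0$ of Theorem \ref{T2} solves \eqref{LP} with an admissible operator $\sA$. So only linear estimates are needed.

\subsection{The adjoint problem}
Multiply \eqref{en1} by $R^{d/2}$ and \eqref{en2} by $R^d$, and let $R\to\infty$. For any solution of \eqref{LP} on $[0,T]$, $T\ge1$, with $\|u_0\|_{L^2}<\infty$, this gives
\begin{equation}\label{L2}
\|u(t)\|_{L^2}\lesssim\|u_0\|_{L^2},\qquad \int_0^T\int_\Omega|u|_\nu^2\,dxdt<\infty .
\end{equation}
Let $\mathsf Ru(\xi)=u(-\xi)$ and fix $T\ge1$. The family $\tilde\sA(t,x)=\mathsf R\sA^*(T-t,x)\mathsf R$ is admissible. Given $\phi$ with $\|\phi\|<\infty$, let $\tilde u$ solve $\sT\tilde u=\tilde\sA\tilde u$ with $\tilde u(0)=\mathsf R\phi$, and define $\mathbb G^*\phi=\mathsf R\tilde u(T)$. Then $\mathbb G^*\chi_0=\chi_0$, and $\mathbb G^*\phi$ obeys Theorem \ref{TL}(I) and \eqref{L2}, with $\phi$ in place of $u_0$ and $t=T$.

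\begin{lemma}\label{dual}
If $\|f_0\|_{L^2}+\|\phi\|_{L^2}<\infty$, then
\[
\int_\Omega(f(T),\phi)_\xi\,dx=\int_\Omega(f_0,\mathbb G^*\phi)_\xi\,dx .
\]
\end{lemma}

\begin{proof}
The function $u^*(t)=\mathsf R\tilde u(T-t)$ satisfies $\sT u^*=-\sA^*u^*$ and $u^*(T)=\phi$. Hence $\int\sT(fu^*)\,d\xi=0$. On the wall, $u^*=\sqrt{2\pi}\chi_0J^*$ for $\xi\cdot n>0$, where $J^*=\int_{\xi\cdot n<0}u^*\chi_0|\xi\cdot n|\,d\xi$. Therefore
\[
\int fu^*\,\xi\cdot n\,d\xi=\sqrt{2\pi}\,(JJ^*-JJ^*)=0 .
\]
Apply Green's formula with the weight $e^{-|\Phi(x)|/R}$. The term containing the gradient of the weight is bounded by $CR^{-1}\int_0^T\int_\Omega|f|_\nu|u^*|_\nu\,dxdt$. By \eqref{L2}, it tends to zero as $R\to\infty$.
\end{proof}

\subsection{Upper bounds}
If $|f_0(x)|_2\to0$ as $|\Phi(x)|\to\infty$, then $\sup_y\|f_0\|_{R,y}\to0$ as $R\to\infty$. So Theorem \ref{T2}(I) follows from \eqref{sup}. For $p\ge2$, H\"older's inequality gives $\|f_0\|_{R,y}\lesssim R^{-d/p}\|f_0\|_{L^p}$, and \eqref{sup} and \eqref{L2} prove (II).

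Let $1\le p<2$. Then $\|f_0\|_{L^2}\lesssim N_p$, so we may assume $T\ge1$. Put $\phi=f(T)$ and $X=\|\phi\|_{L^2}$. By \eqref{sup} and \eqref{L2}, applied to $f$ and to $\mathbb G^*$,
\[
\|\phi\|\lesssim N_p,\qquad \|\mathbb G^*\phi\|_{L^2}\lesssim X,\qquad \|\mathbb G^*\phi\|\lesssim T^{-d/4}X+e^{-\kappa T}N_p .
\]
If $X\le T^{d/4}e^{-\kappa T}N_p$, the $L^2$ bound in (II) already holds. Otherwise $\|\mathbb G^*\phi\|\lesssim T^{-d/4}X$. Let $p'$ be the conjugate exponent of $p$. Lemma \ref{dual} and interpolation between $L^2$ and $L^\infty$ give
\[
X^2\le\|f_0\|_{L^p}\|\mathbb G^*\phi\|_{L^{p'}}\lesssim N_p\,T^{-\frac d2(\frac1p-\frac12)}X ,
\]
which is the $L^2$ bound. Finally, \eqref{sup} with initial time $t/2$ yields
\[
\|f(t)\|\lesssim e^{-\kappa t/2}\|f(t/2)\|+(1+t)^{-d/4}\|f(t/2)\|_{L^2}\lesssim(1+t)^{-\frac d{2p}}N_p .
\]
This proves Theorem \ref{T2}(II).\subsection{Lower bounds}
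Let $\mathfrak m=\int_\Omega\rho[f_0]\,dx\ne0$, $T\ge1$ and $R=R(T)$. For $\Lambda\ge1$ take $\phi=\mathbf 1_{\Omega_{\Lambda R}(0)}\chi_0$. Lemma \ref{dual} and $\mathbb G^*\chi_0=\chi_0$ give
\[
\int_{\Omega_{\Lambda R}(0)}\rho[f(T)]\,dx=\mathfrak m-\int_\Omega\big(f_0,\mathbb G^*(\chi_0-\phi)\big)_\xi\,dx .
\]
By Theorem \ref{TL}(I),
\[
\|\mathbb G^*(\chi_0-\phi)\|\lesssim1,\qquad \|\mathbb G^*(\chi_0-\phi)\|_{R_0,0}\lesssim\|\chi_0-\phi\|_{R,0}\lesssim e^{-\Lambda/4}.
\]
Hence, for every $\ell\ge1$, the last integral is bounded in absolute value by
\[
C\int_{\Omega\setminus\Omega_\ell(0)}|f_0|_2\,dx+C_\ell\,e^{-\Lambda/4}\|f_0\|_{L^2}.
\]
Choose first $\ell$ and then $\Lambda$, both independent of $T$, so that this is at most $|\mathfrak m|/2$. Then
\[
\frac{|\mathfrak m|}2\le\Big|\int_{\Omega_{\Lambda R}(0)}\rho[f(T)]\,dx\Big|\lesssim\min\Big\{(\Lambda R)^d\|f(T)\|,\ (\Lambda R)^{d/2}\|f(T)\|_{L^2}\Big\}.
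\]
Since $R\lesssim\sqrt T$, this proves (III) and completes the proof of Theorem \ref{T2}. \qed

\begin{thebibliography}{99}

\bibitem{AAMN} D. Albritton, S. Armstrong, J.-C. Mourrat and M. Novack, Variational methods for the kinetic Fokker--Planck equation, \emph{Anal. PDE} 17 (2024), 1953--2010.

\bibitem{AG} C. Amrouche and V. Girault, Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension, \emph{Czechoslovak Math. J.} 44 (1994), 109--140.

\bibitem{Aus} P. Auscher, Regularity theorems and heat kernel for elliptic operators, \emph{J. London Math. Soc.} 54 (1996), 284--296.

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

\bibitem{BP} R. Beals and V. Protopopescu, Abstract time-dependent transport equations, \emph{J. Math. Anal. Appl.} 121 (1987), 370--405.

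\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CCD} H. Chen, J.-L. Chen and R. Duan, Half-space problem on the Boltzmann equation with zero Mach number at infinity, arXiv:2605.12914.

\bibitem{CDL} H. Chen, R. Duan and S. Liu, The Boltzmann equation in an infinite layer: spectrum and asymptotics toward the heat equation, arXiv:2511.19950.

\bibitem{CDZ} H. Chen, R. Duan and J. Zhang, Global dynamics of isothermal rarefied gas flows in an infinite layer, arXiv:2411.17068.

\bibitem{DHHM} H. Dietert, F. H\'erau, H. Hutridurga and C. Mouhot, Quantitative geometric control in linear kinetic theory, arXiv:2209.09340.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, \emph{Comm. Math. Phys.} 323 (2013), 177--239.

\bibitem{Grad} H. Grad, Asymptotic theory of the Boltzmann equation II, in \emph{Rarefied Gas Dynamics}, Vol. I, Academic Press, 1963, 26--59.

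\bibitem{Guo04} Y. Guo, The Boltzmann equation in the whole space, \emph{Indiana Univ. Math. J.} 53 (2004), 1081--1094.

\bibitem{Guo10b} Y. Guo, Bounded solutions for the Boltzmann equation, \emph{Quart. Appl. Math.} 68 (2010), 143--148.

\bibitem{Guo10} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010), 713--809.

\bibitem{JSW} S. Jin, Q. Shao and H. Wang, Time-asymptotic behavior of the Boltzmann equation with random inputs in whole space and its stochastic Galerkin approximation, arXiv preprint, December 2025.

\bibitem{Kanai} M. Kanai, Rough isometries, and combinatorial approximations of geometries of non-compact Riemannian manifolds, \emph{J. Math. Soc. Japan} 37 (1985), 391--413.

\bibitem{Kim} C. Kim, Formation and propagation of discontinuity for Boltzmann equation in non-convex domains, \emph{Comm. Math. Phys.} 308 (2011), 641--701.

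\bibitem{LiuYu} T.-P. Liu and S.-H. Yu, Solving Boltzmann equation, Part I: Green's function, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 6 (2011), 115--243.

\bibitem{Moser} J. Moser, A Harnack inequality for parabolic differential equations, \emph{Comm. Pure Appl. Math.} 17 (1964), 101--134.

\bibitem{MT} F. Murat and L. Tartar, $H$-convergence, in \emph{Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, 1997, 21--43.

\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{Necas} J. Ne\v cas, Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la coercitivit\'e des formes formellement positives, in \emph{\'Equations aux d\'eriv\'ees partielles}, Presses de l'Universit\'e de Montr\'eal, 1966, 102--128.

\bibitem{PE} F. O. Porper and S. D. Eidel'man, Two-sided estimates of fundamental solutions of second-order parabolic equations, and some applications, \emph{Russian Math. Surveys} 39:3 (1984), 119--178.

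\bibitem{SC} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, \emph{J. Differential Geom.} 36 (1992), 417--450.

\bibitem{Sturm} K.-T. Sturm, Analysis on local Dirichlet spaces III. The parabolic Harnack inequality, \emph{J. Math. Pures Appl.} 75 (1996), 273--297.

\bibitem{Ukai} S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, \emph{Proc. Japan Acad.} 50 (1974), 179--184.

\bibitem{UA} S. Ukai and K. Asano, Steady solutions of the Boltzmann equation for a gas flow past an obstacle, II. Stability, \emph{Publ. Res. Inst. Math. Sci.} 22 (1986), 1035--1062.

\end{thebibliography}

\end{document}
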